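\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{nrem}{Notational Remark}
\newtheorem{ex}{Example}
\numberwithin{equation}{section}
\numberwithin{thm}{section}
\numberwithin{ex}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\caM}{\mathcal{M}}
\newcommand{\caA}{\mathcal{A}}
\newcommand{\caB}{\mathcal{B}}
\newcommand{\caF}{\mathcal{F}}
\newcommand{\caP}{\mathcal{P}}
\newcommand{\caU}{\mathcal{U}}
\newcommand{\caV}{\mathcal{V}}
\newcommand{\caW}{\mathcal{W}}
\newcommand{\caX}{\mathcal{X}}
\newcommand{\bsa}{\boldsymbol{a}}
\newcommand{\bsb}{\boldsymbol{b}}
\newcommand{\bsd}{\boldsymbol{d}}
\newcommand{\bse}{\boldsymbol{e}}
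\newcommand{\bsp}{\boldsymbol{p}}
\newcommand{\bsq}{\boldsymbol{q}}
\newcommand{\bss}{\boldsymbol{s}}
\newcommand{\bsu}{\boldsymbol{u}}
\newcommand{\bsv}{\boldsymbol{v}}
\newcommand{\bsw}{\boldsymbol{w}}
\newcommand{\bsx}{\boldsymbol{x}}
\newcommand{\bsy}{\boldsymbol{y}}
\newcommand{\bsnu}{\boldsymbol{\nu}}
\newcommand{\bsom}{\boldsymbol{\omega}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\lone}{\mathbf{1}}
\newcommand{\deq}{\mathrel{\mathop:}=}
\newcommand{\brkt}[1]{\langle#1\rangle}
\newcommand{\norm}[1]{\Vert#1\Vert}
\newcommand{\row}[1]{\Vert#1\Vert_{\mathrm{row}}}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Tr}{Tr}

\title[Brown measure and approximate diagonalization]{Brown measure and dimension-free approximate diagonalization}
\author{Claude}
\date{Autonomous unpublished manuscript}

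\begin{document}

\begin{abstract}
We consider small additive perturbations of an arbitrary non-normal contraction $\bsa$ in a von Neumann algebra with a faithful normal tracial state. We prove that within distance $\eps$ of $\bsa$, in operator norm, there is an operator similar to a normal operator with finite spectrum, through a similarity of condition number at most $C\eps^{-5}\log^{2}(1/\eps)$. The constant $C$ is universal. For matrices the bound is therefore independent of the dimension, which answers a 1989 question of Davidson, Herrero and Salinas. We also show that all eigenvalue condition numbers of a matrix contraction can be brought below $5/\eps$, and that this is optimal up to a logarithm. The perturbation is found by maximizing a penalized logarithmic potential of the Brown measure. As a consequence, the hypothesis under which Erd\H{o}s and Ji classified the edges of free circular Brownian motion holds for a generic initial condition.
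\end{abstract}

\maketitle

\section{Introduction}

Throughout the paper $\brkt{\cdot}$ is a faithful normal tracial state on a von Neumann algebra $\caM$. The basic example is $\caM=\C^{N\times N}$ with the normalized trace. The eigenvalue distribution of a matrix has a counterpart for every $\bsa\in\caM$, the \emph{Brown measure} $\rho_{\bsa}$ of \cite{Brown}, which is characterized by its logarithmic potential:
\begin{equation}\label{eq:Brown}
\brkt{\log|\bsa-z|}=\int_{\C}\log|\lambda-z|\,\dd\rho_{\bsa}(\lambda),\qquad z\in\C .
\end{equation}
For non-normal $\bsa$ this measure can be a poor description of the operator. Its support may be smaller than the spectrum, and the resolvent may be huge far from both.

The standard remedy is to perturb $\bsa$. If $\bsx$ is a circular element $*$-free from $\bsa$, then the free circular Brownian motion $\bsa+\sqrt{t}\bsx$ has a Brown measure with bounded density. Erd\H{o}s and Ji \cite{EJ} proved that at each point of its edge this density either jumps or vanishes quadratically, provided that
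\begin{equation}\label{eq:assu}
f_{\bsa}(z)\deq\lim_{\delta\downarrow0}\brkt{(|\bsa-z|^{2}+\delta^{2})^{-1}}>\frac1t\qquad\text{for all }z\in\spec(\bsa).
\end{equation}
They showed that such a hypothesis is needed, and argued from examples that it is typical. Circular noise does not, however, make an operator any easier to diagonalize. The circular element itself is not a spectral operator \cite{DK}, and after a Gaussian perturbation of an $N\times N$ matrix the bulk eigenvalues have condition numbers at least $N^{1/2-o(1)}$ \cite{CEHS}.

This paper addresses the underlying question: \emph{how regular can an arbitrary operator be made by a perturbation of norm $\eps$?} Informally, our answers for $\norm{\bsa}\le1$ are the following. None of the bounds depends on $\bsa$ or on $\caM$.
\begin{itemize}
\item[(a)] (Diagonalization, Theorem \ref{thm:main}) The operator can be made diagonalizable, with finite spectrum and with condition number polynomial in $1/\eps$.
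\item[(b)] (Resolvent, Theorem \ref{thm:res}) The spectrum can be cleared from any prescribed curve of length $L\geq1$, with resolvent of norm $O(L\eps^{-2})$ along the curve.
\item[(c)] (Eigenvalue condition numbers, Theorem \ref{thm:overlap}) For matrices, all spectral projections can be made to have norm at most $5/\eps$.
\end{itemize}
For matrices, (a) settles the problem of Davidson, Herrero and Salinas \cite[Problem 2.11]{DHS}, in the form recalled in \cite{BKMS} and \cite[Section 1.1]{CEHS}: is every contraction within $\eps$ of a matrix whose eigenvector condition number is bounded in terms of $\eps$ alone? The answer is yes. For general $\caM$, (a) says that diagonalizable operators are norm dense. No embedding of $\caM$ into an ultraproduct of matrix algebras is assumed. In Theorem \ref{thm:generic} we deduce that \eqref{eq:assu} holds on an open and dense set of initial conditions, and that for a generic operator the spectrum equals the support of the Brown measure.

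\subsection{Previous works}
We begin with matrices. Davies \cite{Davies} conjectured that every $N\times N$ contraction is within $\eps$ of a matrix with eigenvector condition number at most $C_{N}/\eps$. Banks, Kulkarni, Mukherjee and Srivastava \cite{BKMS} proved this with $C_{N}=O(N^{3/2})$ by adding a Ginibre matrix. Banks, Garza-Vargas, Kulkarni and Srivastava \cite{BGKS} showed that the same perturbation keeps the pseudospectrum away from a grid, a property they named \emph{pseudospectral shattering}. Real and non-Gaussian perturbations are treated in \cite{JSS,EJWegner}. All these bounds are polynomial in $N$. For i.i.d.\ noise such a loss is unavoidable, by the exact results of Bourgade and Dubach \cite{BD} and the general lower bound of Cipolloni, Erd\H{o}s, Henheik and Schr\"oder \cite{CEHS}. The latter authors point out that a specially chosen perturbation might do much better. To our knowledge, no bound independent of $N$ was known.

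We turn to operators. Regularization by a circular element goes back to \'Sniady \cite{Sniady}, and perturbations built from circular elements are central in the construction of invariant subspaces by Haagerup and Schultz \cite{HS09}. The Brown measure of $\bsa+\sqrt t\bsx$ for general $\bsa$ was computed in \cite{Zhong,BYZ}. Its edges were classified in \cite{EJ}, with a finer description of degenerate points in \cite{AK}, and the corresponding local eigenvalue statistics were studied in \cite{CCEJ,CEJ}. The equality $\supp\rho_{\bsa}=\spec(\bsa)$ fails in general, see \cite[Remark 2.16]{EJ}, but was recently proved for polynomials in free semicircular elements \cite{CKMYZ}. On an infinite dimensional Hilbert space, where there is no finite trace, the Fredholm index obstructs approximation by algebraic operators \cite{Voi}. Finally, Szarek \cite{Szarek} showed that matrices cannot be uniformly approximated by orthogonal direct sums of blocks of bounded size. Thus the use of a non-unitary similarity in (a) is essential.

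\subsection{Methods}
We replace the random perturbation by an extremal one. Given a probability measure $\mu$ on $\C$, we maximize
\begin{equation}\label{eq:functional}
\caF(\bse)\deq\int_{\C}\brkt{\log|\bsa+\bse-z|}\,\dd\mu(z)-\eps^{-2}\brkt{\bse^{*}\bse}.
\end{equation}
By \eqref{eq:Brown}, the first term rewards pushing the Brown measure of $\bsa+\bse$ away from $\mu$. Two properties of a maximizer drive the proof.

First, although the penalty is only an $L^{2}$-norm, a maximizer is small in \emph{operator} norm. Shrinking $\bse$ on a projection $\bsp$, with a suitable phase, costs at most a constant times $\brkt{\bsp}$ in the first term, because a determinant has degree one in each column. This is a Bernstein-type inequality at a global maximum. The same principle is used for plank problems in \cite{OM,GKP}. Second, the first term is plurisubharmonic. Near a point where the resolvent is large, a small perturbation with a random phase increases it by more than the penalty allows.

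Taking for $\mu$ the arc length on a fine grid, we obtain bounded Riesz idempotents for the cells of the grid. It remains to replace the operator on each cell by a scalar. Doing this directly is not a small perturbation, since the errors of the many cells add up. In Lemma \ref{lem:round} we build an adapted inner product, following Rota \cite{Rota}, and compress the correction to a subspace on which the two inner products are comparable. The resulting error is removed by a fixed point argument in the manner of Friedrichs \cite{Friedrichs}.

\subsection{Organization}
The results are stated in Section \ref{sec:result} and illustrated in Section \ref{sec:ex}. Section \ref{sec:prelim} collects the facts we need about determinants. Theorems \ref{thm:main} and \ref{thm:res} are proved in Section \ref{sec:proof}, and Theorems \ref{thm:overlap} and \ref{thm:generic} in Appendices \ref{app:overlap} and \ref{app:generic}.

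\begin{nrem}
For $\bsy\in\caM$ we put $|\bsy|\deq(\bsy^{*}\bsy)^{1/2}$, $\norm{\bsy}_{1}\deq\brkt{|\bsy|}$ and $\norm{\bsy}_{2}\deq\brkt{\bsy^{*}\bsy}^{1/2}$. The operator norm is $\norm{\cdot}$. Projections are self-adjoint; idempotents need not be. As usual, the idempotent belonging to an eigenvalue of a matrix is nevertheless called its spectral projection.
\end{nrem}
\begin{nrem}
We write $D(z,r)$ and $\overline D(z,r)$ for open and closed disks, $\dd^{2}z$ for Lebesgue measure, and $\log^{+}\deq\max(\log,0)$. The letter $C$ denotes universal constants.
\end{nrem}

\section{Definitions and main results}\label{sec:result}

\begin{defn}
An operator $\bsb\in\caM$ is \emph{diagonalizable} if $\bsb=\bss\bsd\bss^{-1}$, where $\bss\in\caM$ is invertible and $\bsd\in\caM$ is normal with finite spectrum. Its \emph{condition number} $\kappa(\bsb)$ is the infimum of $\norm{\bss}\norm{\bss^{-1}}$ over all such representations.
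\end{defn}
For matrices, $\kappa$ is the usual eigenvector condition number. A diagonalizable $\bsb$ can be written as $\sum_{\lambda}\lambda P_{\lambda}$ with mutually annihilating idempotents $P_{\lambda}$. Its Brown measure is $\sum_{\lambda}\brkt{P_{\lambda}}\delta_{\lambda}$, and $\norm{g(\bsb)}\le\kappa(\bsb)\max|g|$ for every function $g$ on its spectrum. In particular the \emph{eigenvalue condition numbers} $\norm{P_{\lambda}}$ are at most $\kappa(\bsb)$.

\subsection{Results}

\begin{thm}\label{thm:main}
There is a universal constant $C$ with the following property. For every $(\caM,\brkt{\cdot})$, every $\bsa\in\caM$ with $\norm{\bsa}\le1$ and every $0<\eps\le1/2$, there is a diagonalizable $\bsb\in\caM$ such that
\begin{equation}\label{eq:main}
\norm{\bsb-\bsa}\le\eps,\qquad
\kappa(\bsb)\le C\eps^{-5}\log^{2}(1/\eps),\qquad
\#\spec(\bsb)\le C\eps^{-4}\log^{2}(1/\eps).
\end{equation}
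\end{thm}

The analytic core of the proof is the next statement, in which $\bsa$ may have any norm.

\begin{thm}\label{thm:res}
Let $\bsa\in\caM$ and $\eps,\eta>0$. Let $\mu$ be a compactly supported Borel probability measure on $\C$ such that
\begin{equation}\label{eq:thin}
\mu\big(\overline D(z,\eta)\big)\ge500\,\frac{\eta^{2}}{\eps^{2}}\qquad\text{for all }z\in\supp\mu .
\end{equation}
Then there is $\bsb\in\caM$ with $\norm{\bsb-\bsa}\le\eps$ that satisfies the following.
\begin{itemize}
\item[(i)] {\rm(Resolvent)} For all $z\in\supp\mu$, the operator $\bsb-z$ is invertible and $\norm{(\bsb-z)^{-1}}\le1/\eta$.
\item[(ii)] {\rm(Integrals)} For every Borel set $S\subset\supp\mu$ and every Borel function $\phi$ with $|\phi|\le1$,
\begin{equation}\label{eq:integral}
\Big\Vert\int_{S}\phi(z)(\bsb-z)^{-1}\,\dd\mu(z)\Big\Vert\le\frac{7}{\eps}\,\mu(S)^{1/2}.
\end{equation}
\end{itemize}
\end{thm}

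For instance, if $\mu$ is the normalized arc length on a curve of length $L\ge1$ and $\eps\le1$, then \eqref{eq:thin} holds with $\eta=\eps^{2}/(500L)$. Part (i) is thus a dimension-free form of pseudospectral shattering. For matrices we may also take $\mu$ to be a planar measure, which gives the correct power of $\eps$.

\begin{thm}\label{thm:overlap}
Let $A\in\C^{N\times N}$ with $\norm{A}\le1$, and let $0<\eps\le1/2$. There is a diagonalizable $B$ with $\norm{B-A}\le\eps$ whose spectral projections satisfy
\begin{equation}\label{eq:l2}
\sum_{\lambda\in\spec(B)}|y^{*}P_{\lambda}x|^{2}\le\frac{25}{\eps^{2}}\qquad\text{for all unit vectors }x,y\in\C^{N}.
\end{equation}
In particular $\max_{\lambda}\norm{P_{\lambda}}\le5/\eps$. Moreover, $\kappa(B)\le5N/\eps$, and
\begin{equation}\label{eq:calculus}
\norm{g(B)}\le\frac{20}{\eps}\sup|\partial_{\bar z}g|\qquad\text{for all }g\in C^{1}_{c}(D(0,2)).
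\end{equation}
\end{thm}

\begin{rem}[Sharpness]
By Example \ref{ex:Jordan}, the bound on $\norm{P_{\lambda}}$ is optimal up to a factor $O(\log(1/\eps))$. The same example shows that the exponent $5$ in \eqref{eq:main} cannot be lowered below $1$. We do not determine the best exponent. The bound $\kappa(B)\le5N/\eps$ improves the constant in Davies' conjecture from $N^{3/2}$ to $N$. Our proofs use global maximality, and we make no claim about efficient algorithms.
\end{rem}

\subsection{Genericity of condition \eqref{eq:assu}}
Let $\bsx$ be a circular element $*$-free from $\caM$, in a larger algebra. We recall the content of \cite[Theorem 2.10]{EJ}. If $\bsa$ satisfies \eqref{eq:assu}, then $\rho_{\bsa+\sqrt t\bsx}$ has a positive density on the open set $\{f_{\bsa}>1/t\}$, whose boundary is $\{f_{\bsa}=1/t\}$. The density jumps to zero at the boundary points where $\nabla f_{\bsa}\ne0$. At the others it vanishes quadratically, away from at most one direction.

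\begin{thm}\label{thm:generic}
Equip $\caM$ with the norm topology.
\begin{itemize}
\item[(i)] For each $t>0$, the set $\caU_{t}$ of operators satisfying \eqref{eq:assu} is open and dense. So is the set $\caV_{t}$ of those $\bsa\in\caU_{t}$ for which $\nabla f_{\bsa}$ does not vanish on $\{f_{\bsa}=1/t\}$.
\item[(ii)] For all $\bsa$ in a dense $G_{\delta}$ set, \eqref{eq:assu} holds for every $t>0$, and $\spec(\bsa)$ is totally disconnected and equal to $\supp\rho_{\bsa}$.
\end{itemize}
\end{thm}

Hence for a generic initial condition the dichotomy of \cite{EJ} holds at all times. At a fixed time, the whole edge is sharp for an open and dense set of initial conditions. This gives a precise meaning to the typicality of \eqref{eq:assu} suggested in \cite[Remark 2.8]{EJ}.

\section{Examples}\label{sec:ex}

The first two examples show the limits of our results. The third is an application, and the fourth makes the functional \eqref{eq:functional} explicit.

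\begin{ex}\label{ex:Jordan}
Let $J$ be the nilpotent Jordan block of size $N=\lceil\log_{2}(1/\eps)\rceil$. For $|z|\le1/2$, the vector $v=(1,z,\dots,z^{N-1})^{\intercal}$ satisfies $\norm{(J-z)v}=|z|^{N}\le\eps\norm{v}$. If $B$ is diagonalizable and $\norm{B-J}\le\eps$, it follows that
\[
\frac1{2\eps}\le\norm{(B-z)^{-1}}\le\sum_{\lambda}\frac{\norm{P_{\lambda}}}{|\lambda-z|},\qquad z\in D(0,1/2)\setminus\spec(B).
\]
The average of $|\lambda-z|^{-1}$ over $z\in D(0,1/2)$ is at most $4$. Therefore
\[
\kappa(B)\ge\max_{\lambda}\norm{P_{\lambda}}\ge\frac{1}{8\eps\lceil\log_{2}(1/\eps)\rceil}.
\]
\end{ex}

\begin{ex}
The trace cannot be dispensed with. If $\bsb$ is within $1/2$ of the unilateral shift on $\ell^{2}$, then $\bsb-z$ is Fredholm of index $-1$ for all $|z|<1/2$. So $\spec(\bsb)$ contains a disk.
\end{ex}

\begin{ex}
The algebra $\prod_{k}\C^{N_{k}\times N_{k}}$ of bounded block diagonal operators carries a faithful normal tracial state. By Theorem \ref{thm:main}, each of its elements is a norm limit of block diagonal operators that are annihilated by a polynomial. Quasidiagonal operators are the norm limits of block diagonal ones \cite{Halmos}. Hence every quasidiagonal operator is a norm limit of algebraic quasidiagonal operators.
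\end{ex}

\begin{ex}
Let $\mu$ be uniform on $D(0,2)$. Its logarithmic potential equals $|\lambda|^{2}/8$ plus a constant on that disk. For matrices with $\norm{A},\norm{E}\le1$, up to an additive constant,
\[
N\caF(E)=\frac18\sum_{j=1}^{N}|\lambda_{j}(A+E)|^{2}-\frac1{\eps^{2}}\Tr E^{*}E .
\]
The matrix in Theorem \ref{thm:overlap} is thus obtained by making the eigenvalues as large as possible, at a quadratic cost.
\end{ex}

\section{Preliminaries}\label{sec:prelim}

\subsection{The Fuglede--Kadison determinant}
For $\bsy\in\caM$ let
\[
\ell(\bsy)\deq\brkt{\log|\bsy|}=\inf_{\delta>0}\tfrac12\brkt{\log(\bsy^{*}\bsy+\delta^{2})}\in[-\infty,\infty).
\]
For matrices, $\ell(\bsy)=N^{-1}\log|\det\bsy|$. We use the following standard facts; see also \cite[Section 2]{HS07}.

\begin{prop}[\cite{FK,Brown}]\label{prop:FK}
Let $\bsy,\bsw\in\caM$.
\begin{itemize}
\item[(i)] $\ell(\bsy\bsw)=\ell(\bsy)+\ell(\bsw)$.
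\item[(ii)] The function $\zeta\mapsto\ell(\bsy+\zeta\bsw)$ is subharmonic on $\C$, or identically $-\infty$.
\item[(iii)] The probability measure $\rho_{\bsy}=(2\pi)^{-1}\Delta\,\ell(\bsy-\cdot)$ is supported in $\spec(\bsy)$ and satisfies \eqref{eq:Brown}. If $g$ is holomorphic near $\spec(\bsy)$, then $\brkt{g(\bsy)}=\int g\,\dd\rho_{\bsy}$.
\end{itemize}
\end{prop}

We also use that in $\caM$ every operator has a polar decomposition $\bsy=\bsu|\bsy|$ with $\bsu$ unitary. For a projection $\bsq$ and $\bsy\in\bsq\caM\bsq$ we write $\ell_{\bsq}(\bsy)\deq\ell(\bsy+1-\bsq)$. If $\alpha\bsq\le|\bsy|\le\beta\bsq$, then $\ell_{\bsq}(\bsy)$ lies between $\brkt{\bsq}\log\alpha$ and $\brkt{\bsq}\log\beta$.

\begin{lem}\label{lem:Schur}
Write $\bsy=(\bsy_{ij})_{i,j=1,2}$ in blocks with respect to a projection $\bsq$ and its complement $1-\bsq$.
\begin{itemize}
\item[(i)] If $\bsy_{22}$ is invertible in $(1-\bsq)\caM(1-\bsq)$, then
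$\ell(\bsy)=\ell_{\bsq}(\bsy_{11}-\bsy_{12}\bsy_{22}^{-1}\bsy_{21})+\ell_{1-\bsq}(\bsy_{22})$.
\item[(ii)] If $\bsy=\bsy\bsq$, then $\rho_{\bsy}(\C\setminus\{0\})\le\brkt{\bsq}$.
\end{itemize}
\end{lem}
\begin{proof}
We have
\[
\bsy=(1+\bsy_{12}\bsy_{22}^{-1})\big[(\bsy_{11}-\bsy_{12}\bsy_{22}^{-1}\bsy_{21})+\bsy_{22}\big](1+\bsy_{22}^{-1}\bsy_{21}).
\]
The outer factors have spectrum $\{1\}$, so $\ell$ vanishes on them by Proposition \ref{prop:FK} (iii). This proves (i). If $\bsy=\bsy\bsq$ and $z\neq0$, then (i) gives $\ell(\bsy-z)=\ell_{\bsq}(\bsy_{11}-z\bsq)+\brkt{1-\bsq}\log|z|$. The first term is subharmonic, so $\rho_{\bsy}\ge\brkt{1-\bsq}\delta_{0}$.
\end{proof}

\subsection{Almost maximizers}
Fix $\bsa\in\caM$, $\eps>0$ and a compactly supported probability measure $\mu$. We consider the functional \eqref{eq:functional} on the ball $\caB\deq\{\bse\in\caM:\norm{\bse}\le2\eps\}$, and write it as
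\[
\caF(\bse)=F(\bsa+\bse)-\eps^{-2}\norm{\bse}_{2}^{2},\qquad F(\bsb)\deq\int\ell(\bsb-z)\,\dd\mu(z).
\]
For $\gamma\ge0$, we call $\bse\in\caB$ a \emph{$\gamma$-maximizer} if $\caF(\bse)>-\infty$ and
\begin{equation}\label{eq:Ekeland}
\caF(\bse')\le\caF(\bse)+\gamma\norm{\bse'-\bse}_{1}\qquad\text{for all }\bse'\in\caB .
\end{equation}

\begin{lem}\label{lem:exist}
A $\gamma$-maximizer exists for every $\gamma>0$. If $\caM$ is finite dimensional, one exists also for $\gamma=0$.
\end{lem}
\begin{proof}
The ball $\caB$ is complete for $\norm{\cdot}_{2}$. It is then complete for $\norm{\cdot}_{1}$, since $\norm{\bsy}_{1}^{2}\le\norm{\bsy}_{2}^{2}\le\norm{\bsy}\norm{\bsy}_{1}$. For fixed $\delta>0$, polynomial approximation shows that $\bsy\mapsto\brkt{\log(\bsy^{*}\bsy+\delta^{2})}$ is $\norm{\cdot}_{1}$-continuous on norm bounded sets. Hence $\ell$ is upper semicontinuous and bounded above on such sets. By Fatou's lemma the same is true of $\caF$ on $\caB$. By \eqref{eq:Brown}, the average of $F(\bsa+\zeta)$ over the circle $|\zeta|=\eps$ is at least $\log\eps$, so $\caF$ is not identically $-\infty$.

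Ekeland's principle \cite{Ekeland} states that an upper semicontinuous function on a complete metric space, bounded above and not identically $-\infty$, has for each $\gamma>0$ a point with the property \eqref{eq:Ekeland}. In finite dimension $\caB$ is compact, and $\caF$ attains its maximum.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:res}}\label{sec:proof}

We first derive the two properties of almost maximizers described in the introduction. They yield Theorem \ref{thm:res}. We then prove a purely operator theoretic lemma and combine the two.

\begin{lem}\label{lem:norm}
If $\gamma\le1/(100\eps)$, then every $\gamma$-maximizer satisfies $\norm{\bse}\le\eps$.
\end{lem}
\begin{proof}
Let $\bsp\deq\lone_{(\eps,\infty)}(|\bse|)$. We must show that $\bsp=0$. For $\zeta\ne0$ put $\bse_{\zeta}\deq\bse(1-\bsp+\zeta\bsp)$. Then
\begin{equation}\label{eq:factor}
\bsa+\bse_{\zeta}-z=\big[(\bsa-z)(1-\bsp+\zeta^{-1}\bsp)+\bse\big](1-\bsp+\zeta\bsp).
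\end{equation}
Define
\[
\psi(\xi)\deq\int\ell\big((\bsa-z)(1-\bsp+\xi\bsp)+\bse\big)\,\dd\mu(z),\qquad\xi\in\C .
\]
We have $\psi(1)=F(\bsa+\bse)>-\infty$. The integrand is locally bounded above in $\xi$, uniformly in $z\in\supp\mu$. So $\psi$ is subharmonic, by Proposition \ref{prop:FK} (ii) and the theorems of Fatou and Fubini. By \eqref{eq:factor} and Proposition \ref{prop:FK} (i),
\[
F(\bsa+\bse_{\zeta})=\psi(1/\zeta)+\brkt{\bsp}\log|\zeta| .
\]
The maximum principle on $\overline D(0,2)$ provides $\zeta$ with $|\zeta|=1/2$ and $\psi(1/\zeta)\ge\psi(1)$. For this $\zeta$,
\begin{equation}\label{eq:loss}
F(\bsa+\bse_{\zeta})\ge F(\bsa+\bse)-\brkt{\bsp}\log2 .
\end{equation}
On the other hand $\bse_{\zeta}\in\caB$, and
\[
\norm{\bse}_{2}^{2}-\norm{\bse_{\zeta}}_{2}^{2}=\tfrac34\norm{\bse\bsp}_{2}^{2}\ge\tfrac34\eps^{2}\brkt{\bsp},\qquad
\norm{\bse_{\zeta}-\bse}_{1}\le\tfrac32\norm{\bse\bsp}_{1}\le3\eps\brkt{\bsp}.
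\]
Inserting these bounds and \eqref{eq:loss} into \eqref{eq:Ekeland} gives
\[
\big(\tfrac34-\log2\big)\brkt{\bsp}\le3\gamma\eps\brkt{\bsp}\le0.03\brkt{\bsp}.
\]
Since $\frac34-\log2>0.05$ and the trace is faithful, $\bsp=0$.
\end{proof}

\begin{lem}\label{lem:gain}
Let $\bse$ be a $\gamma$-maximizer with $\gamma\le1/(100\eps)$, and let $\bsb\deq\bsa+\bse$. For a partial isometry $\bsw\in\caM$ and $0<r\le\eps$, define
\[
G(z)\deq\frac1{2\pi}\int_{0}^{2\pi}\ell(\bsb-z+r\mathrm{e}^{\ii\varphi}\bsw)\,\dd\varphi-\ell(\bsb-z).
\]
Then $G$ is well defined and nonnegative $\mu$-almost everywhere, and
\begin{equation}\label{eq:gain}
\int G\,\dd\mu\le\Big(\frac{r^{2}}{\eps^{2}}+\gamma r\Big)\brkt{\bsw^{*}\bsw}.
\end{equation}
\end{lem}
\begin{proof}
Since $F(\bsb)$ is finite, so is $\ell(\bsb-z)$ for $\mu$-almost all $z$. For these $z$ we have $G(z)\ge0$ by subharmonicity. By Lemma \ref{lem:norm}, $\bse'=\bse+r\mathrm{e}^{\ii\varphi}\bsw$ belongs to $\caB$. It satisfies $\norm{\bse'-\bse}_{1}=r\brkt{\bsw^{*}\bsw}$, and the average of $\norm{\bse'}_{2}^{2}$ over $\varphi$ is $\norm{\bse}_{2}^{2}+r^{2}\brkt{\bsw^{*}\bsw}$. Averaging \eqref{eq:Ekeland} over $\varphi$ gives \eqref{eq:gain}.
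\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:res}]
As $\mu$ is a probability measure, \eqref{eq:thin} forces $\eta\le\eps/22$. Let $\bse$ be a $\gamma$-maximizer with $\gamma\deq\min\{1/(100\eps),\eta/\eps^{2}\}$, and put $\bsb\deq\bsa+\bse$. Then $\norm{\bsb-\bsa}\le\eps$ by Lemma \ref{lem:norm}, and Lemma \ref{lem:gain} gives
\begin{equation}\label{eq:gain2}
\int G\,\dd\mu\le\frac{2r^{2}}{\eps^{2}}\brkt{\bsw^{*}\bsw}\qquad\text{whenever }\eta\le r\le\eps .
\end{equation}

We first prove (i). Fix $z_{0}\in\supp\mu$ and write $\bsb-z_{0}=\bsu|\bsb-z_{0}|$ with $\bsu$ unitary. Let
\[
\bsq\deq\lone_{[0,2\eta)}(|\bsb-z_{0}|),\qquad\bsw\deq\bsu\bsq,\qquad r\deq12\eta\le\eps .
\]
It suffices to show that $\bsq=0$. For $|z-z_{0}|\le\eta$, decompose
\[
\bsy\deq\bsu^{*}(\bsb-z)=|\bsb-z_{0}|+(z_{0}-z)\bsu^{*}
\]
into blocks with respect to $\bsq$ and $1-\bsq$. The first summand is block diagonal, at most $2\eta$ on $\bsq$ and at least $2\eta$ on $1-\bsq$. The second has norm at most $\eta$. Hence
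\[
\norm{\bsy_{11}}\le3\eta,\qquad\norm{\bsy_{12}},\norm{\bsy_{21}}\le\eta,\qquad\norm{\bsy_{22}^{-1}}\le1/\eta ,
\]
and the Schur complement $\Sigma\deq\bsy_{11}-\bsy_{12}\bsy_{22}^{-1}\bsy_{21}$ has norm at most $4\eta$. Since $\bsu^{*}(\bsb-z+\zeta\bsw)=\bsy+\zeta\bsq$, Lemma \ref{lem:Schur} (i) shows that
\[
\ell(\bsb-z+\zeta\bsw)=\ell_{\bsq}(\Sigma+\zeta\bsq)+\ell_{1-\bsq}(\bsy_{22}),\qquad\zeta\in\C .
\]
The first term on the right is at most $\brkt{\bsq}\log(4\eta)$ for $\zeta=0$, and at least $\brkt{\bsq}\log(8\eta)$ for $|\zeta|=r$. Thus $G\ge\brkt{\bsq}\log2$ almost everywhere on $\overline D(z_{0},\eta)$. Since $G\ge0$ elsewhere, \eqref{eq:thin} and \eqref{eq:gain2} give
\[
500\log2\cdot\frac{\eta^{2}}{\eps^{2}}\brkt{\bsq}\le288\,\frac{\eta^{2}}{\eps^{2}}\brkt{\bsq}.
\]
As $500\log2>346$, we conclude that $\bsq=0$. This proves (i).

Next we prove (ii). Write $R_{z}\deq(\bsb-z)^{-1}$ for $z\in\supp\mu$, and let $\bsw$ be any partial isometry. By Proposition \ref{prop:FK},
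\[
\ell(\bsb-z+\zeta\bsw)-\ell(\bsb-z)=\ell(1+\zeta R_{z}\bsw)=\int\log|1+\zeta\lambda|\,\dd\rho_{R_{z}\bsw}(\lambda).
\]
Averaging over $|\zeta|=r$, we get
\begin{equation}\label{eq:logplus}
G(z)=\int\log^{+}(r|\lambda|)\,\dd\rho_{R_{z}\bsw}(\lambda).
\end{equation}
The measure $\rho_{R_{z}\bsw}$ depends measurably on $z$, being the Laplacian of a jointly measurable function. For $\tau>0$ let
\[
m(\tau)\deq\int_{S}\rho_{R_{z}\bsw}(\{\lambda:|\lambda|>\tau\})\,\dd\mu(z).
\]
We claim that
\begin{equation}\label{eq:weak}
m(\tau)\le\brkt{\bsw^{*}\bsw}\min\Big\{\mu(S),\frac{12}{\eps^{2}\tau^{2}}\Big\}.
\end{equation}
The first bound is Lemma \ref{lem:Schur} (ii) with $\bsq=\bsw^{*}\bsw$. It implies the second when $\tau<2/\eps$. When $\tau>1/\eta$ we have $m(\tau)=0$ by part (i). In the remaining range $r\deq2/\tau$ lies in $[\eta,\eps]$, so \eqref{eq:logplus} and \eqref{eq:gain2} give $m(\tau)\log2\le8(\eps\tau)^{-2}\brkt{\bsw^{*}\bsw}$. This proves \eqref{eq:weak}.

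Let $T$ be the integral in \eqref{eq:integral}. The trace of an operator is the mean of its Brown measure, so
\begin{equation}\label{eq:trace}
|\brkt{T\bsw}|\le\int_{S}\int|\lambda|\,\dd\rho_{R_{z}\bsw}(\lambda)\,\dd\mu(z)=\int_{0}^{\infty}m(\tau)\,\dd\tau\le\frac{2\sqrt{12}}{\eps}\,\mu(S)^{1/2}\brkt{\bsw^{*}\bsw}.
\end{equation}
Finally, write $T=\bsv|T|$ with $\bsv$ unitary. For $0<\sigma<\norm{T}$, take $\bsp\deq\lone_{(\sigma,\infty)}(|T|)\ne0$ and $\bsw\deq\bsp\bsv^{*}$. Then $\brkt{T\bsw}=\brkt{|T|\bsp}\ge\sigma\brkt{\bsp}$ and $\brkt{\bsw^{*}\bsw}=\brkt{\bsp}$. Hence \eqref{eq:trace} yields $\sigma\le7\mu(S)^{1/2}/\eps$, which proves (ii).
\end{proof}

The next lemma passes from bounded Riesz idempotents to a diagonalizable operator. The point is that the size of the perturbation is not proportional to any power of the number $n$ of idempotents.

\begin{lem}\label{lem:round}
Let $\bsb\in\caM$, and let $P_{1},\dots,P_{n}\in\caM$ be idempotents that commute with $\bsb$, with $P_{j}P_{k}=0$ for $j\ne k$ and $\sum_{k}P_{k}=1$. Let $c_{1},\dots,c_{n}\in\C$ be distinct, let $h>0$ and $K,\Lambda\ge1$, and assume that for all $k$ and all integers $m\ge0$
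\begin{equation}\label{eq:round_assu}
\norm{(\bsb-c_{k})^{m}P_{k}}\le K\Big(\frac{h}{\sqrt2}\Big)^{m},\qquad\sum_{j\ne k}\frac{h^{2}}{|c_{j}-c_{k}|^{2}}\le\Lambda^{2}.
\end{equation}
Then there is a diagonalizable $\bsb'\in\caM$ with spectrum in $\{c_{1},\dots,c_{n}\}$ such that
\[
\norm{\bsb'-\bsb}\le3\cdot10^{4}K\Lambda^{2}h,\qquad\kappa(\bsb')\le5Kn .
\]
\end{lem}
\begin{proof}
\emph{Step 1: an adapted inner product.} Define
\[
T_{k,m}\deq h^{-m}(\bsb-c_{k})^{m}P_{k},\qquad H_{k}\deq\sum_{m\ge0}T_{k,m}^{*}T_{k,m},\qquad H\deq\sum_{k}H_{k},\qquad\bss\deq H^{1/2}.
\]
By \eqref{eq:round_assu}, $P_{k}^{*}P_{k}\le H_{k}\le2K^{2}$. Since $\sum_{k}P_{k}=1$, the Cauchy--Schwarz inequality gives $\sum_{k}P_{k}^{*}P_{k}\ge1/n$. Thus $1/n\le H\le2K^{2}n$, and
\begin{equation}\label{eq:kappa_s}
\norm{\bss}\norm{\bss^{-1}}\le\sqrt2Kn .
\end{equation}
We have $HP_{k}=H_{k}$. Hence the idempotents
\[
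\Pi_{k}\deq\bss P_{k}\bss^{-1}=\bss^{-1}H_{k}\bss^{-1}
\]
are self-adjoint, and they form an orthogonal decomposition of the identity. We call an operator \emph{block diagonal} if it commutes with all $\Pi_{k}$. Put $Z\deq\sum_{k}(\bsb-c_{k})P_{k}$. From $T_{k,m}Z=hT_{k,m+1}$ we get $Z^{*}HZ\le h^{2}H$. Therefore
\begin{equation}\label{eq:frame}
\bss\bsb\bss^{-1}=\bsd+\bsnu,\qquad\bsd\deq\sum_{k}c_{k}\Pi_{k},\qquad\bsnu\deq\bss Z\bss^{-1},\qquad\norm{\bsnu}\le h,
\end{equation}
where $\bsnu$ is block diagonal. On a single block, $\bss$ is much better conditioned than \eqref{eq:kappa_s} suggests:
\begin{equation}\label{eq:block}
\norm{\bss^{-1}\Pi_{k}}^{2}=\norm{\bss^{-1}P_{k}^{*}P_{k}\bss^{-1}}\le\norm{\Pi_{k}}\le1,\qquad
\norm{\bss\Pi_{k}}^{2}=\norm{\bss\Pi_{k}\bss}=\norm{H_{k}}\le2K^{2}.
\end{equation}

\emph{Step 2: compression.} Let
\[
\theta\deq\frac1{100\Lambda},\qquad\bsq\deq\lone_{[\theta,\sqrt2K/\theta]}(\bss).
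\]
For every $\bsy\in\caM$ we then have
\begin{equation}\label{eq:amplify}
\norm{\bss^{-1}\bsq\bsy\bsq\bss}\le\sqrt2K\theta^{-2}\norm{\bsy}.
\end{equation}
Moreover $1-\bsq\le\theta^{2}\bss^{-2}+\theta^{2}\bss^{2}/(2K^{2})$, so \eqref{eq:block} gives $\norm{\Pi_{k}(1-\bsq)}\le\sqrt2\theta$ for every $k$. Introduce the norm $\row{\bsy}\deq\max_{k}\norm{\Pi_{k}\bsy}$, which satisfies $\row{\bsy\bsy'}\le\row{\bsy}\norm{\bsy'}$, and the linear map
\[
L(\bsy)\deq\bsy-\bsq\bsy\bsq=\bsy(1-\bsq)+(1-\bsq)\bsy\bsq .
\]
For block diagonal $\bsy$ we have $\Pi_{k}L(\bsy)=\bsy\Pi_{k}(1-\bsq)+\Pi_{k}(1-\bsq)\bsy\bsq$, and hence
\begin{equation}\label{eq:L}
\row{L(\bsy)}\le3\theta\norm{\bsy}.
\end{equation}

\emph{Step 3: inverting the commutator with $\bsd$.} For $\bsy\in\caM$ define
\[
\caP[\bsy]\deq\sum_{k}\Pi_{k}\bsy\Pi_{k},\qquad\caA[\bsy]\deq\sum_{j\ne k}\frac{\Pi_{j}\bsy\Pi_{k}}{c_{j}-c_{k}} .
\]
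Then $\caP[\caA[\bsy]]=0$ and $\bsd\caA[\bsy]-\caA[\bsy]\bsd=\bsy-\caP[\bsy]$. We claim that
\begin{equation}\label{eq:PA}
\norm{\caP[\bsy]}\le\row{\bsy},\qquad\norm{\caA[\bsy]}\le\frac{\Lambda}{h}\row{\bsy}.
\end{equation}
The first bound is clear. For the second, write $\caA[\bsy]=\sum_{j}\Pi_{j}\bsy D_{j}$ with $D_{j}\deq\sum_{k\ne j}(c_{j}-c_{k})^{-1}\Pi_{k}$. Then, by \eqref{eq:round_assu},
\[
\caA[\bsy]^{*}\caA[\bsy]=\sum_{j}D_{j}^{*}\bsy^{*}\Pi_{j}\bsy D_{j}\le\row{\bsy}^{2}\sum_{k}\sum_{j\ne k}\frac{\Pi_{k}}{|c_{j}-c_{k}|^{2}}\le\frac{\Lambda^{2}}{h^{2}}\row{\bsy}^{2}.
\]

\emph{Step 4: the fixed point.} Let $\caX$ be the set of pairs $(\bsv,\bsom)\in\caM^{2}$ with
\[
\caP[\bsv]=\bsv,\qquad\caP[\bsom]=0,\qquad\norm{\bsv}\le\frac{h}{8\Lambda},\qquad\norm{\bsom}\le\frac12 .
\]
It is complete for the metric $\varrho\deq\max\{4\Lambda h^{-1}\norm{\bsv_{1}-\bsv_{2}},\norm{\bsom_{1}-\bsom_{2}}\}$. Consider the map $(\bsv,\bsom)\mapsto(\bsv',\bsom')$ given by
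\[
\bsv'\deq\caP\big[L(\bsnu+\bsv)(1+\bsom)\big],\qquad
\bsom'\deq-\caA\big[(L(\bsnu+\bsv)-\bsv)(1+\bsom)\big].
\]
On $\caX$ we have $\norm{\bsnu+\bsv}\le2h$ and $\norm{1+\bsom}\le3/2$, and $\row{L(\bsnu+\bsv)}\le6\theta h$ by \eqref{eq:L}. So \eqref{eq:PA} gives
\[
\norm{\bsv'}\le9\theta h\le\frac h{8\Lambda},\qquad\norm{\bsom'}\le\frac32\Big(6\theta\Lambda+\frac18\Big)\le\frac12 ,
\]
and $\caX$ is mapped into itself. For two points of $\caX$ at distance $\varrho$, we vary one factor at a time in each product and use the same bounds:
\begin{align*}
4\Lambda h^{-1}\norm{\bsv_{1}'-\bsv_{2}'}&\le\big(\tfrac92\theta+24\theta\Lambda\big)\varrho\le0.3\varrho,\\
\norm{\bsom_{1}'-\bsom_{2}'}&\le\big(\tfrac38(1+3\theta)+6\theta\Lambda+\tfrac18\big)\varrho\le0.6\varrho .
\end{align*}
The map is therefore a contraction. Let $(\bsv,\bsom)$ be its fixed point, and put $Y\deq(L(\bsnu+\bsv)-\bsv)(1+\bsom)$. Since $\caP[\bsv\bsom]=\bsv\caP[\bsom]=0$, the equation $\bsv'=\bsv$ says that $\caP[Y]=0$. The equation $\bsom'=\bsom$ then gives $\bsd\bsom-\bsom\bsd=-Y$. Consequently
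\begin{equation}\label{eq:intertwine}
\big(\bsd+\bsnu-\bsq(\bsnu+\bsv)\bsq\big)(1+\bsom)=\bsd+\bsd\bsom+Y=(1+\bsom)\bsd .
\end{equation}
Define $\bsb'\deq\bsb-\bss^{-1}\bsq(\bsnu+\bsv)\bsq\bss$. By \eqref{eq:frame} and \eqref{eq:intertwine},
\[
\bsb'=\bss^{-1}(1+\bsom)\,\bsd\,(1+\bsom)^{-1}\bss .
\]
Since $\norm{1+\bsom}\norm{(1+\bsom)^{-1}}\le3$, \eqref{eq:kappa_s} gives $\kappa(\bsb')\le3\sqrt2Kn\le5Kn$. Finally, by \eqref{eq:amplify}, $\norm{\bsb'-\bsb}\le2\sqrt2K\theta^{-2}h\le3\cdot10^{4}K\Lambda^{2}h$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $M\ge2$ be an integer to be chosen, and let $h\deq4/M$. Divide the square $[-2,2]^{2}\subset\C$ into $n=M^{2}$ squares $Q_{k}$ of side $h$, with centers $c_{k}$. The grid $\Gamma\deq\bigcup_{k}\partial Q_{k}$ has length $|\Gamma|=8(M+1)\le64/h$. Let $\mu$ be the normalized arc length on $\Gamma$. For $z\in\Gamma$ and $\eta\le1$ we have $\mu(\overline D(z,\eta))\ge\eta h/64$. So \eqref{eq:thin}, with $\eps/2$ in place of $\eps$, holds for all sufficiently small $\eta$.

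Let $\bsb_{0}$ be the operator provided by Theorem \ref{thm:res}, so that $\norm{\bsb_{0}-\bsa}\le\eps/2$. Its spectrum lies in $D(0,2)\setminus\Gamma$. The Riesz idempotents $P_{k}$ of the squares $Q_{k}$ are therefore defined, commute with $\bsb_{0}$, annihilate each other and sum to $1$. They satisfy
\[
(\bsb_{0}-c_{k})^{m}P_{k}=\frac1{2\pi\ii}\oint_{\partial Q_{k}}(z-c_{k})^{m}(z-\bsb_{0})^{-1}\,\dd z .
\]
On $\partial Q_{k}$ we have $|z-c_{k}|\le h/\sqrt2$ and $|\dd z|=|\Gamma|\,\dd\mu$, and $\mu(\partial Q_{k})=4h/|\Gamma|$. Hence \eqref{eq:integral} gives
\[
\norm{(\bsb_{0}-c_{k})^{m}P_{k}}\le\frac{|\Gamma|}{2\pi}\cdot\frac{14}{\eps}\Big(\frac{4h}{|\Gamma|}\Big)^{1/2}\Big(\frac h{\sqrt2}\Big)^{m}\le\frac{36}{\eps}\Big(\frac h{\sqrt2}\Big)^{m}.
\]
At most $8i$ centers are at distance $ih$ from a given one in the maximum norm. So \eqref{eq:round_assu} holds with
\[
K=36/\eps,\qquad\Lambda^{2}=8(1+\log M).
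\]
Lemma \ref{lem:round} now provides a diagonalizable $\bsb$ with
\[
\norm{\bsb-\bsb_{0}}\le\frac{C(1+\log M)}{\eps M},\qquad\kappa(\bsb)\le\frac{180M^{2}}{\eps},\qquad\#\spec(\bsb)\le M^{2}.
\]
Take $M\deq\lceil C_{1}\eps^{-2}\log(1/\eps)\rceil$ with a sufficiently large universal constant $C_{1}$. Then $\norm{\bsb-\bsb_{0}}\le\eps/2$, and \eqref{eq:main} follows.
\end{proof}

\appendix

\section{Proof of Theorem \ref{thm:overlap}}\label{app:overlap}

Let $\dd\mu=(4\pi)^{-1}\dd^{2}z$ on $D(0,2)$. By Lemma \ref{lem:exist} there is a $0$-maximizer $E$. Put $B\deq A+E$. By Lemma \ref{lem:norm}, $\norm{E}\le\eps$, so all eigenvalues of $B$ lie in $D(0,2)$. Fix unit vectors $x,y$ and let
\[
u(z)\deq y^{*}(B-z)^{-1}x .
\]
We apply Lemma \ref{lem:gain} with $\bsw=xy^{*}$. Since $\det(B-z+\zeta xy^{*})=(1+\zeta u(z))\det(B-z)$, we have $G=N^{-1}\log^{+}(r|u|)$, while $\brkt{\bsw^{*}\bsw}=N^{-1}$. Thus
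\[
\int\log^{+}(r|u|)\,\dd\mu\le\frac{r^{2}}{\eps^{2}},\qquad0<r\le\eps .
\]
Choosing $r=2/\tau$, we obtain
\begin{equation}\label{eq:weak_matrix}
\mu(\{|u|>\tau\})\le\frac{6}{\eps^{2}\tau^{2}}
\end{equation}
for $\tau\ge2/\eps$. For smaller $\tau$ the right-hand side exceeds one, so \eqref{eq:weak_matrix} holds for all $\tau>0$.

A pole of $u$ of order $k$ contributes an amount of order $\tau^{-2/k}$ to the left-hand side as $\tau\to\infty$. Hence all poles of $u$ are simple. As $x$ and $y$ are arbitrary, $B$ is diagonalizable, and $u(z)=\sum_{\lambda}(y^{*}P_{\lambda}x)/(\lambda-z)$. It follows that
\[
\lim_{\tau\to\infty}\tau^{2}\mu(\{|u|>\tau\})=\frac14\sum_{\lambda}|y^{*}P_{\lambda}x|^{2}.
\]
Together with \eqref{eq:weak_matrix}, this proves \eqref{eq:l2}.

Integrating \eqref{eq:weak_matrix} over $\tau$, and using that $\mu$ has mass one, we get $\int|u|\,\dd\mu\le2\sqrt6/\eps\le5/\eps$. For $g\in C^{1}_{c}(D(0,2))$ the Cauchy--Pompeiu formula gives
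\[
y^{*}g(B)x=\frac1\pi\int\partial_{\bar z}g(z)\,u(z)\,\dd^{2}z=4\int\partial_{\bar z}g\;u\,\dd\mu ,
\]
and \eqref{eq:calculus} follows.

Finally, let $\sigma\deq\sum_{\lambda}\norm{P_{\lambda}}\le5N/\eps$ and $H\deq\sum_{\lambda}P_{\lambda}^{*}P_{\lambda}/\norm{P_{\lambda}}$. Then $H\le\sigma$. For any vector $v$, the Cauchy--Schwarz inequality gives $\norm{v}^{2}\le(\sum_{\lambda}\norm{P_{\lambda}v})^{2}\le\sigma\,v^{*}Hv$, so $H\ge1/\sigma$. Since $HP_{\lambda}=P_{\lambda}^{*}H$, the matrix $H^{1/2}BH^{-1/2}$ is normal. Hence $\kappa(B)\le\sigma$. \qed

\section{Proof of Theorem \ref{thm:generic}}\label{app:generic}

By Theorem \ref{thm:main} and scaling, diagonalizable operators are dense in $\caM$. If $\bsb$ is diagonalizable and $z\in\spec(\bsb)$, then the projection $\bsp$ onto the kernel of $\bsb-z$ is nonzero, and $\brkt{(|\bsb-z|^{2}+\delta^{2})^{-1}}\ge\brkt{\bsp}/\delta^{2}$. Thus $f_{\bsb}=\infty$ on $\spec(\bsb)$, and $\caU_{t}$ is dense for every $t$.

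The function $f_{\bsb}$ is smooth on $\C\setminus\spec(\bsb)$, and $f_{\alpha\bsb}(z)=\alpha^{-2}f_{\bsb}(z/\alpha)$ for $\alpha>0$. By Sard's theorem there are $\alpha$ arbitrarily close to $1$ for which $\alpha^{2}/t$ is a regular value of $f_{\bsb}$. For these, $\alpha\bsb\in\caV_{t}$. So $\caV_{t}$ is dense as well.

To prove openness, note that $f_{\bsa}(z)$ is jointly lower semicontinuous in $(\bsa,z)$, being a supremum of continuous functions. Let $\bsa_{k}\to\bsa$. Suppose first that $\bsa_{k}\notin\caU_{t}$ for all $k$. Then there are $z_{k}\in\spec(\bsa_{k})$ with $f_{\bsa_{k}}(z_{k})\le1/t$. Any limit point $z$ of $(z_{k})$ satisfies $z\in\spec(\bsa)$ and $f_{\bsa}(z)\le1/t$, so $\bsa\notin\caU_{t}$. Thus $\caU_{t}$ is open. Suppose next that $\bsa\in\caU_{t}$ and $\bsa_{k}\in\caU_{t}\setminus\caV_{t}$. Choose $z_{k}$ with $f_{\bsa_{k}}(z_{k})=1/t$ and $\nabla f_{\bsa_{k}}(z_{k})=0$. These points are bounded by $\norm{\bsa_{k}}+\sqrt t$. A limit point $z$ has $f_{\bsa}(z)\le1/t$, so $z\notin\spec(\bsa)$. Near such a pair $(\bsa,z)$ the function and its gradient are jointly continuous. Hence $f_{\bsa}(z)=1/t$ and $\nabla f_{\bsa}(z)=0$, that is, $\bsa\notin\caV_{t}$. This proves (i).

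For (ii), let $\caW_{k}$ be the set of operators whose spectrum is covered by finitely many pairwise disjoint open disks of radius less than $1/k$. It is open by upper semicontinuity of the spectrum, and it contains all diagonalizable operators. So $\bigcap_{k}(\caU_{1/k}\cap\caW_{k})$ is a dense $G_{\delta}$ set. Let $\bsa$ belong to it. Then $f_{\bsa}=\infty$ on $\spec(\bsa)$, so \eqref{eq:assu} holds for all $t$. Each point of $\spec(\bsa)$ lies in relatively open and closed subsets $S\subset\spec(\bsa)$ of arbitrarily small diameter, so the spectrum is totally disconnected. By Proposition \ref{prop:FK} (iii), $\rho_{\bsa}(S)$ is the trace of the Riesz idempotent of $S$. This idempotent is nonzero, and its trace equals that of its range projection, which is positive. Hence $\supp\rho_{\bsa}=\spec(\bsa)$. \qed

\end{document}
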